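\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\rd}{{\rm d}}
\newcommand{\ph}{\varphi}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cZ}{{\mathcal Z}}

\begin{document}

\title{Non-integrability of the $\phi^4$ wave equation on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
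We prove that, on the circle and on every flat torus, each real analytic conserved quantity of the cubic Klein-Gordon equation defined near a stable vacuum is functionally dependent on energy and momentum. The conserved quantity may be nonlocal, and no genericity condition is imposed on the parameters. We first expand around the spatially homogeneous oscillations, which leads to an infinite linear hierarchy. We then determine the leading term of its solutions by counting three-wave resonances, whose strength is computed by residue calculus.
\end{abstract}

\section{Introduction}

The $\phi^4$ model describes a real scalar field in a quartic potential. It appears in the theory of domain walls, of structural phase transitions and of the early universe, and it is a standard testing ground for the approach of nonlinear fields to thermal equilibrium. Statistical descriptions of the model take it for granted that energy and momentum are its only conserved quantities. This is far from obvious: the sine-Gordon equation agrees with a $\phi^4$ equation up to terms of order five, and it has infinitely many.

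\medskip

Let $\Lambda = \bR^d/\Gamma$, $d \geq 1$, be a flat torus, with the measure $\rd x$ normalized to have total mass one. On $\Lambda$ we consider the equation
\begin{equation}\label{eq:kg}
\partial_t^2 u - \Delta u + V'(u) = 0, \qquad V(u) = \frac{\mu}{2} u^2 + \frac{\lambda}{4} u^4 ,
\end{equation}
with real parameters $\mu$ and $\lambda \neq 0$. The pair $(u,v) = (u,\partial_t u)$ evolves in the real Hilbert space $X^s = H^s(\Lambda) \times H^{s-1}(\Lambda)$, and the flow preserves the energy and the momentum
\begin{equation}
H = \int_\Lambda \rd x \, \Big( \frac{v^2 + |\nabla u|^2}{2} + V(u) \Big), \qquad P = (P_1, \dots, P_d) = \int_\Lambda \rd x \, v \, \nabla u \, .
\end{equation}
A function $F$ on an open set $\cO \subset X^s$ is real analytic if it is locally the sum of a normally convergent series of continuous homogeneous polynomials. We call it a first integral if
\begin{equation}\label{eq:fi}
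\rd F (u,v) \, [\, v , \Delta u - V'(u) \,] = 0 \qquad \text{for all smooth } (u,v) \in \cO .
\end{equation}
The solutions of (\ref{eq:kg}) which do not depend on $x$ are those of the anharmonic oscillator
\begin{equation}\label{eq:osc}
\ph'' + V'(\ph) = 0 \, .
\end{equation}
We will prove the following statement.

\begin{theorem}\label{thm:main}
Let $\mu \in \bR$, $\lambda \neq 0$, $s \geq 1$ and $s > d/2$. Consider an open set $\cO \subset X^s$ and a function $F : \cO \to \bR$ such that
\begin{itemize}
\item $\cO$ is connected and contains the orbit of a non-constant periodic solution of (\ref{eq:osc}),
\item $F$ is a real analytic first integral of (\ref{eq:kg}).
\end{itemize}
Then
\begin{equation}\label{eq:claim}
\rd F \wedge \rd H \wedge \rd P_1 \wedge \dots \wedge \rd P_d = 0 \qquad \text{on } \cO .
\end{equation}
In particular, $F$ is an analytic function of $H$ and $P$ near every point of $\cO$ at which $\rd H, \rd P_1, \dots, \rd P_d$ are linearly independent.
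\end{theorem}

{\it Remark.} The first assumption holds for every ball around a vacuum $(q_*,0)$, where $q_*$ is a local minimum of $V$. This covers the massive equation with either sign of $\lambda$, the defocusing massless equation, and the double well. The differentials of $H$ and $P$ are independent on a dense open set. Indeed, by analyticity it suffices to exhibit one such point, and one can take $v=1$ and any $u$ with linearly independent partial derivatives.

\medskip

The theorem has an immediate consequence for normal forms. Let $\Gamma^*$ be the lattice of all $n \in \bR^d$ for which $e^{i n \cdot x}$ is $\Gamma$-periodic, and put $\cZ = \Gamma^* \setminus \{0\}$ and $\cK = \{ |n|^2 : n \in \cZ \}$. For $\kappa \in \cK$, the linear Klein-Gordon equation conserves
\[ J_\kappa = \sum_{|n|^2 = \kappa} \big( |\widehat v_n|^2 + (\kappa + \mu) |\widehat u_n|^2 \big) . \]

\begin{corollary}\label{cor:bnf}
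For $\mu > 0$ and $\lambda, s$ as above, there is no real analytic diffeomorphism $\Psi$ between neighborhoods of the origin in $X^s$ such that $J_\kappa \circ \Psi$ is a first integral of (\ref{eq:kg}) for $d+2$ different values of $\kappa$.
\end{corollary}

In fact, the differentials of these $d+2$ functions would be independent on a dense open set, and yet lie in the span of $\rd H, \rd P_1, \dots, \rd P_d$. On the circle and for almost every $\mu>0$, Birkhoff normal form theory makes the $J_\kappa$ conserved up to any prescribed order; see \cite{BDGS}, and \cite{Bo,BG} for related results. Corollary \ref{cor:bnf} says that this procedure converges for no value of $\mu$.

\medskip

Our approach is to expand $F$ in the directions transversal to the homogeneous states. We write
\[ u = q + w, \qquad w = \sum_{n \in \cZ} w_n e^{i n \cdot x}, \qquad v = p + \sum_{n \in \cZ} \pi_n e^{i n \cdot x}, \qquad \zeta = (w_n, \pi_n)_{n \in \cZ}, \]
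and $F = \sum_{k \geq 0} F_k (q,p;\zeta)$, with $F_k$ homogeneous of degree $k$ in $\zeta$. Then (\ref{eq:fi}) becomes the infinite linear hierarchy
\begin{equation}\label{eq:hier}
\cD_0 F_k + \cD_1 F_{k-1} + \cD_2 F_{k-2} + \cD_3 F_{k-3} = 0, \qquad k \geq 0,
\end{equation}
where terms with a negative index are absent and
\begin{equation}
\begin{split}
\cD_0 &= p \, \partial_q - V'(q) \partial_p + \sum_{n \in \cZ} \Big( \pi_n \partial_{w_n} - \big(|n|^2 + V''(q)\big) w_n \partial_{\pi_n} \Big), \\
\cD_1 &= -3\lambda q \sum_{n \in \cZ} (w^2)_n \, \partial_{\pi_n}, \\
\cD_2 &= -3 \lambda q \, (w^2)_0 \, \partial_p - \lambda \sum_{n \in \cZ} (w^3)_n \, \partial_{\pi_n}, \qquad \cD_3 = - \lambda (w^3)_0 \, \partial_p \, .
\end{split}
\end{equation}
We use (\ref{eq:hier}) only for finitely supported $\zeta$, so all sums are finite. The first non-zero term $F_k$ is invariant under the flow linearized around a solution of (\ref{eq:osc}). The next equation imposes a solvability condition on $F_k$ whenever three Floquet exponents of this flow are in resonance. We will show that these conditions force $F_k$ to be a polynomial in $P$, with coefficients depending on the energy. Subtracting it and repeating the argument gives (\ref{eq:claim}).

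\medskip

The use of resonances to constrain the leading term of a first integral goes back to Poincar\'e \cite{Po}; see also the survey \cite{Ko}. For wave equations on the whole space, Zakharov and Schulman \cite{ZaS} related additional invariants to functions which are additive on resonant manifolds. Expansions along a particular solution are the basis of the work of Ziglin \cite{Zi} and of Morales-Ruiz, Ramis and Sim\'o \cite{MRS} on meromorphic integrals of finite dimensional systems. In \cite{MRS}, residues in higher variational equations serve as obstructions to complete integrability when the first variational equation is of Lam\'e type, as it is here. Complex contour integrals along resonant periodic orbits are also used by Yagasaki \cite{Y}.

\medskip

For Klein-Gordon equations in one space dimension, the nonlinearities admitting higher local conservation laws or symmetries were studied by Dodd and Bullough \cite{DB} and classified by Zhiber and Shabat \cite{ZhS}. The $\phi^4$ equation is not among them. It also fails the Painlev\'e test \cite{CMOR}; logarithmic terms in singular solutions of nonlinear wave equations are analyzed in \cite{KL}. Further evidence against integrability comes from the exponentially small radiation of approximate breathers, predicted in \cite{SK} and established for generic odd analytic nonlinearities in \cite{GGSZ}. These results do not exclude nonlocal conserved quantities, such as the spectral invariants of the periodic sine-Gordon equation \cite{Mc}. To our knowledge, the existence of an additional analytic first integral of (\ref{eq:kg}) had not been ruled out in any dimension.

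\medskip

Two difficulties distinguish our problem from the classical ones. First, $F$ may be defined only on a small ball, so it cannot be continued to the complex singularities of the orbit, as the methods of \cite{Zi,MRS} require. Second, a given triple of modes is resonant at only finitely many of the available energies. Poincar\'e's argument, which needs an accumulation of resonances, therefore gives no identity at a fixed order of the expansion. We overcome this by using the infinitely many degrees of freedom. A fixed mode, coupled to two modes of size $L$, is resonant at a number of energies proportional to $L$. The solvability condition then gives a holomorphic function of the energy which has that many zeros but grows only polynomially in $L$. Such a function is exponentially small, and the limit $L \to \infty$ yields exact identities for the fixed mode. The couplings at these resonances have to be non-zero, but no lower bound on them is needed. This is checked by computing one residue.

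\medskip

We should point out the limits of the result. The residue computation uses the fact that the nonlinearity is cubic, and we make no claim for other potentials. Analyticity in the energy is also essential, so the theorem says nothing about first integrals which are merely smooth.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We write points of $X^s$, and of its complexification, as $(q,p,\zeta)$, and we set $h(q,p) = p^2/2 + V(q)$. Let $\gamma \subset \cO$ be the given periodic orbit, with energy $E_*$ and minimal period $T_*$. Since $\gamma$ is compact, $F$ extends holomorphically to a union $\cU$ of small complex balls centered at the points of $\gamma$.

The orbit has a turning point, at which $V' \neq 0$. Hence, for complex $E$ near $E_*$, there is a solution $\ph = \ph_E$ of (\ref{eq:osc}), depending holomorphically on $E$, with
\[ h(\ph, \ph') = E, \qquad \ph'(0) = 0, \]
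and $\ph_{E_*}$ parametrizes $\gamma$. It has a period $T(E)$ which is holomorphic in $E$ and is the minimal positive period when $E$ is real. We fix a convex open set $\Sigma \subset \bC$ containing $[0,T_*]$, and a disc $\bD_*$ around $E_*$, so small that $\ph_E$ is holomorphic on $\Sigma$ and
\[ T(E) \in \Sigma, \qquad (\ph_E(t), \ph_E'(t), 0) \in \cU \qquad \text{for all } E \in \bD_*, \; t \in \Sigma . \]

\begin{proof}[Proof of Theorem \ref{thm:main}]
The argument has five steps.

\medskip

{\it Step 1. Linearization.} Along $\ph$, a Fourier mode with $|n|^2 = \kappa$ obeys, to first order, the Hill equation
\begin{equation}\label{eq:hill}
y'' + (\kappa + \mu + 3 \lambda \ph^2) \, y = 0 \, .
\end{equation}
In Proposition \ref{prop:floquet} we find a domain $\bD \subset \bD_*$, meeting the real axis, on which all these equations have holomorphic bases of Floquet solutions. In Proposition \ref{prop:indep} we show that their multipliers are multiplicatively independent functions of $E$. We put
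\[ \cA = \{ (\ph_E(t), \ph'_E(t)) : E \in \bD, \; t \in \Sigma \} \subset \bC^2 . \]
The map $(E,t) \mapsto (\ph, \ph')$ has Jacobian $-1$, so $\cA$ is open.

\bigskip

{\it Step 2. The hierarchy.} By a \emph{holomorphic first integral} we mean a function $G$, holomorphic on a neighborhood of $\cA \times \{0\}$ in the complexification of $X^s$, whose Taylor coefficients $G_k(q,p;\zeta)$ satisfy (\ref{eq:hier}) for $(q,p) \in \cA$ and finitely supported $\zeta$. On trigonometric polynomials of bounded degree, the left side of (\ref{eq:fi}) is holomorphic in $\cU$ and zero at the real points. It is therefore zero, and $F$ is a holomorphic first integral. So is $g(H,P)$, for every $g$ holomorphic on $\bD \times \bC^d$.

\bigskip

{\it Step 3. Resonances.} In Proposition \ref{prop:count} we consider a fixed mode $n$ and two modes $N, N'$ of size $L$, in a suitable direction, with $n + N + N' = 0$. We prove that the triple is resonant, with non-zero coupling, for at least $c_0 L$ energies in a fixed compact subset of $\bD$.

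\bigskip

{\it Step 4. Uniqueness of the leading term.} Using Steps 1 and 3, we prove the following in Theorem \ref{thm:unique}. If $G$ is a holomorphic first integral with $G_j = 0$ for all $j<k$, then $G_k = g(h,P)$. Here $g(E, \cdot)$ is a homogeneous polynomial of degree $k/2$ with coefficients holomorphic in $\bD$, and $g=0$ if $k$ is odd.

\bigskip

{\it Step 5. Conclusion.} The momentum $P$ is a quadratic form in $\zeta$ alone, and $H = h + O(\|\zeta\|^2)$. In the situation of Step 4, $G - g(H,P)$ is thus a holomorphic first integral whose Taylor coefficients vanish up to and including order $k$. By induction there are $g_0, g_1, \dots$ such that, for every $k$,
\[ F^{(k)} = F - \sum_{j<k} g_j (H,P) \]
is $O(\|\zeta\|^k)$ near each point of $\cA \times \{0\}$. The form in (\ref{eq:claim}) does not change when $F$ is replaced by $F^{(k)}$. It therefore vanishes to infinite order on $\cA \times \{0\}$. This set contains points of $\cO$, because $\bD$ meets the real axis. Since the form is analytic and $\cO$ is connected, (\ref{eq:claim}) follows. The last assertion of the theorem follows by taking $H, P_1, \dots, P_d$ as part of a local system of coordinates.
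\end{proof}

\section{Floquet Solutions of the Linearized Equation}\label{sec:floquet}

\begin{proposition}\label{prop:floquet}
There is a domain $\bD \subset \bD_*$, meeting the real axis, such that the following holds for $E \in \bD$.
\begin{itemize}
\item[(i)] The function $\ph$ is meromorphic on $\bC$. Its square is elliptic, with period lattice $\cL$, and has one double pole modulo $\cL$ and no other poles. There are $\nu \in \{1,2\}$ and a primitive vector $\tau = \tau(E)$ of $\cL$ with
\[ T = \nu \tau, \qquad \ph(t+\tau) = (-1)^{\nu-1} \ph(t) . \]
The map $E \mapsto \tau$ is biholomorphic from $\bD$ onto a disc $\{ |\tau - \tau_0| < r \}$ with $\tau_0 > 0$.
\item[(ii)] For every $\kappa \in \cK$, equation (\ref{eq:hill}) has meromorphic solutions $y^{\pm}_\kappa$ with
\[ y^\pm_\kappa (0) = 1, \qquad (y^\pm_\kappa)'(0) = \pm i \Omega_\kappa . \]
They have double poles at the poles of $\ph$ and no other poles, and every translation in $\cL$ multiplies them by constants. In particular,
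\[ y^\pm_\kappa (t + \tau) = e^{\pm i \theta_\kappa} y^\pm_\kappa (t) . \]
\item[(iii)] The functions $\Omega_\kappa$ and $\theta_\kappa$ are holomorphic on $\bD$, and
\begin{equation}\label{eq:asy}
C^{-1} \sqrt{\kappa} \leq |\Omega_\kappa| \leq C \sqrt{\kappa}, \qquad |\theta_\kappa - \sqrt{\kappa} \, \tau| \leq C
\end{equation}
with $C$ independent of $\kappa$ and $E$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $z = \lambda \ph^2$ and $\epsilon = \lambda E$. Then
\begin{equation}\label{eq:z}
(z')^2 = 8 \epsilon z - 4 \mu z^2 - 2 z^3, \qquad z'' = 4 \epsilon - 4 \mu z - 3 z^2 .
\end{equation}
The cubic polynomial has simple roots when $\epsilon$ lies in
\[ \cE = \bC \setminus \{ 0, -\mu^2/4 \} . \]
For such $\epsilon$ we have $z = -2 \wp(t - t_0) - 2\mu/3$, where $\wp$ is the Weierstrass function of a lattice $\cL$ depending locally holomorphically on $\epsilon$ (see \cite[Chapter 20]{WW}). The zeros of $z$ are double. Hence $\ph$ is meromorphic, and translations in $\cL$ multiply it by $\pm 1$. For real $E$ near $E_*$ with $\epsilon \in \cE$, write $T = \nu \tau$ with $\tau > 0$ primitive in $\cL$. Since $2\tau$ is a period of $\ph$ and $T$ is minimal, we have $\nu \in \{1,2\}$ and $\ph(t + \tau) = (-1)^{\nu - 1} \ph(t)$. These relations persist for nearby complex $E$.

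Let $Q = \kappa + \mu + 3z$ be the coefficient in (\ref{eq:hill}). It is even about a pole $t_0$, with leading term $-6 (t-t_0)^{-2}$. The indicial roots are $-2$ and $3$. Their difference is odd, so the Frobenius recursion, which proceeds in steps of two, produces no logarithm. It gives an even solution starting with $(t-t_0)^{-2}$ and an odd one starting with $(t-t_0)^3$. All solutions of (\ref{eq:hill}) are thus meromorphic on $\bC$, with at most double poles.

To construct the Floquet solutions we use Hermite's method for the Lam\'e equation \cite[Chapter 23]{WW}. Define
\begin{equation}\label{eq:edges}
\epsilon_1(\kappa) = \frac{\kappa (\kappa - 3\mu)}{9}, \qquad \epsilon_2(\kappa) = \frac{(\kappa + \mu)(\kappa - 3\mu)}{12},
\end{equation}
and
\[ M = z^2 - \frac{2}{3} (\kappa - 3\mu) \, z + 4 (\epsilon_1 - \epsilon) . \]
Substituting (\ref{eq:z}) gives $M''' + 4 Q M' + 2 Q' M = 0$. The quantity $Q M^2 + M M''/2 - (M')^2/4$ is therefore independent of $t$. We call it $\omega_\kappa^2$ and evaluate it at a zero of $z$, where $z' = 0$ and $z'' = 4\epsilon$:
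\begin{equation}\label{eq:omega}
\omega_\kappa^2 = Q M^2 + \frac{M M''}{2} - \frac{(M')^2}{4} = \frac{64}{3} \, \kappa \, (\epsilon - \epsilon_1)(\epsilon - \epsilon_2) .
\end{equation}
Suppose that $\omega_\kappa \neq 0$. Since $M'(0) = 0$, (\ref{eq:omega}) shows that $M(0) \neq 0$. By (\ref{eq:omega}) again, the elliptic functions
\[ r^\pm = \frac{M'/2 \pm i \omega_\kappa}{M} \]
solve the Riccati equation $(r^\pm)' + (r^\pm)^2 + Q = 0$. Thus $y^\pm_\kappa (t) = \exp \int_0^t r^\pm$ solves (\ref{eq:hill}) near $t=0$, and extends meromorphically, with $\Omega_\kappa = \omega_\kappa / M(0)$. Its logarithmic derivative is $\cL$-periodic, so translations in $\cL$ multiply it by constants. Moreover,
\[ y^+_\kappa y^-_\kappa = M/M(0) . \]
The right side is $\cL$-periodic and has poles of order four. It follows that both factors have double poles, and that their multipliers are reciprocal. We denote the multiplier of $y^+_\kappa$ under translation by $\tau$ by
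\[ \varrho_\kappa = y^+_\kappa(\tau) . \]

We now choose $\bD$. The numbers (\ref{eq:edges}) tend to infinity with $\kappa$, and $\tau$ is not constant, by Lemma \ref{lm:nonconst} below. There is therefore a real $E_0$ near $E_*$ such that $\lambda E_0 \in \cE$, $\tau'(E_0) \neq 0$, and $\omega_\kappa \neq 0$ for all $\kappa \in \cK$. These properties hold on a complex neighborhood of $E_0$. We take for $\bD$ the preimage, under a local chart $\tau$, of a small disc centered at $\tau_0 = \tau(E_0)$, with $\overline{\bD}$ inside this neighborhood. On $\bD$ we choose holomorphic branches of $\omega_\kappa$ and of $\theta_\kappa = -i \log \varrho_\kappa$.

The bounds (\ref{eq:asy}) are clear for any finite set of $\kappa$. As $\kappa \to \infty$ we have, uniformly for $E \in \bD$ and $t \in [0,\tau]$, and with the appropriate branch of the square root,
\[ M = \frac{4}{9} \kappa^2 \big( 1 + O(\kappa^{-1}) \big), \qquad \omega_\kappa = \frac{4}{9} \kappa^{5/2} \big( 1 + O(\kappa^{-1}) \big) . \]
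For large $\kappa$ we can thus take $\theta_\kappa = \omega_\kappa \int_0^\tau \rd t / M$, and (\ref{eq:asy}) follows.
\end{proof}

The construction above makes sense for all $\epsilon \in \cE$. The simple root $z(0)$ of the cubic in (\ref{eq:z}), and with it the function $z$, the lattice $\cL$ and the vector $\tau$, continue analytically along every path in $\cE$. The functions $\omega_\kappa$ and $\varrho_\kappa$ continue along every path which also avoids $\epsilon_1(\kappa)$ and $\epsilon_2(\kappa)$. Changing the sign of $\omega_\kappa$ exchanges $y^+_\kappa$ and $y^-_\kappa$, and so replaces $\varrho_\kappa$ by $\varrho_\kappa^{-1}$. These continuations concern only the equations (\ref{eq:osc}) and (\ref{eq:hill}); the function $F$ is never continued outside $\cU$.

\begin{proposition}\label{prop:indep}
Let $(m_\kappa)_{\kappa \in \cK}$ be a finitely supported family of integers. If $\prod_\kappa e^{i m_\kappa \theta_\kappa} = 1$ identically on $\bD$, then $m_\kappa = 0$ for all $\kappa$.
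\end{proposition}

\begin{proof}
Let $B_\kappa = \{ \epsilon_1(\kappa), \epsilon_2(\kappa) \} \cap \cE$. We have
\[ \epsilon_1 - \epsilon_2 = \frac{(\kappa - 3\mu)^2}{36}, \qquad 12 \epsilon_2 - 9 \epsilon_1 = \mu (\kappa - 3\mu) . \]
The two numbers coincide only when both are zero, so the points of $B_\kappa$ are simple zeros of $\omega_\kappa^2$.

We claim that $B_\kappa$ determines $\kappa > 0$. If $B_\kappa$ has two elements, the larger one is $\epsilon_1$. Then $\kappa$ is recovered from the second identity when $\mu \neq 0$, and from $\epsilon_1 = \kappa^2/9$ when $\mu = 0$. The only other cases are
\[ B_{3\mu} = \emptyset, \qquad B_{3\mu/2} = \{ -5\mu^2/16 \}, \qquad B_{2\mu} = \{ -2\mu^2/9 \} \]
for $\mu > 0$, and $B_{-\mu} = \{ 4\mu^2/9 \}$ for $\mu < 0$. This proves the claim.

Suppose now that there is a non-trivial relation $\prod \varrho_\kappa^{m_\kappa} = 1$, and choose one with minimal support $K$. Given $\epsilon_* \in \cE$, continue it along a loop which runs to a point close to $\epsilon_*$, goes once around a small circle centered at $\epsilon_*$, and returns the same way. We choose the loop to avoid the sets $B_\kappa$, $\kappa \in K$. Along it, $z$ and $\tau$ return to themselves, while $\omega_\kappa$ changes sign exactly when $\epsilon_* \in B_\kappa$. Dividing the old relation by the new one, we find
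\[ \prod_{\kappa \in K \, : \; \epsilon_* \in B_\kappa} \varrho_\kappa^{2 m_\kappa} = 1 . \]
By minimality, $\epsilon_*$ belongs to all or to none of the sets $B_\kappa$, $\kappa \in K$. These sets are therefore equal, and $K$ has a single element $\kappa$. But then $\varrho_\kappa$ is constant, which contradicts the next lemma.
\end{proof}

\begin{lemma}\label{lm:nonconst}
Neither $\tau$ nor any of the multipliers $\varrho_\kappa$ is a constant function of $\epsilon$.
\end{lemma}

\begin{proof}
We continue these functions along a path which ends by following the positive real axis to infinity. In terms of the variables $\epsilon^{1/4} t$ and $\epsilon^{-1/2} z$, equations (\ref{eq:z}) and (\ref{eq:hill}) keep their form, with $(\epsilon, \mu, \kappa)$ replaced by $(1, \epsilon^{-1/2} \mu, \epsilon^{-1/2} \kappa)$. The limiting cubic $8z - 2z^3$ has simple roots. Hence $\epsilon^{1/4} \tau$ converges to a non-zero vector $\tau_\infty$ of the limiting lattice. In particular, $\tau$ is not constant.

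Consider translation by $\epsilon^{1/4} \tau$ on the solutions of the rescaled Hill equation, written as a matrix acting on the Cauchy data at $t=0$. By continuous dependence along a path avoiding the poles, this matrix converges to that of the translation by $\tau_\infty$ for
\[ y'' + 3 \phi^2 y = 0, \qquad \text{where } \phi'' + \phi^3 = 0, \quad \phi(t + \tau_\infty) = \pm \phi(t) . \]
Two independent solutions are $\phi'$ and $t \phi' + \phi$. They are translated into $\pm \phi'$ and $\pm (t\phi' + \phi + \tau_\infty \phi')$. The limiting matrix is thus a non-trivial Jordan block, with eigenvalue $1$ or $-1$. If $\varrho_\kappa$ were constant, it would be equal to this eigenvalue. The translation would then be a scalar for all large $\epsilon$, since it is diagonal in the basis $y^\pm_\kappa$. Its limit would be a scalar too, a contradiction.
\end{proof}

\section{Counting Resonances with Non-Zero Coupling}\label{sec:res}

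We abbreviate $y^\pm_{|n|^2}$, $\Omega_{|n|^2}$, $\theta_{|n|^2}$ to $y^\pm_n$, $\Omega_n$, $\theta_n$. For $n_1, n_2, n_3 \in \cZ$ with $n_1 + n_2 + n_3 = 0$, and for signs $\sigma_1, \sigma_2, \sigma_3$, we define the coupling
\begin{equation}\label{eq:coupling}
C^{\sigma_1 \sigma_2 \sigma_3}_{n_1 n_2 n_3} (E) = \int_0^{T} \rd t \; \ph \, y^{\sigma_1}_{n_1} y^{\sigma_2}_{n_2} y^{\sigma_3}_{n_3} .
\end{equation}
We say that $b \in \Gamma^*$ is \emph{admissible} for $n \in \cZ$ if
\begin{equation}\label{eq:adm}
|n|^2 |b|^2 \neq 3 (n \cdot b)^2, \qquad b \cdot (n - n') \neq 0 \quad \text{for all } n' \in \cZ \setminus \{ n \} \text{ with } |n'| = |n| .
\end{equation}
Taking $n' = -n$ shows that then $b \cdot n \neq 0$. The conditions (\ref{eq:adm}) exclude the zero sets of finitely many non-zero polynomials in $b$. Every finite subset of $\cZ$ therefore has a common admissible vector. When $d=1$, every $b \neq 0$ is admissible.

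\begin{proposition}\label{prop:count}
Fix $n \in \cZ$, a sign $\sigma$, a vector $m \in \Gamma^*$, and $b$ admissible for $n$. For $L \in \bN$ put
\begin{equation}\label{eq:NN}
N = L b + m, \qquad N' = -N - n .
\end{equation}
There is $c_0 > 0$ such that, for all large $L$, there are at least $c_0 L$ distinct energies $E \in \bD$ with $|\tau(E) - \tau_0| < r/2$ and
\begin{equation}\label{eq:res}
e^{i \nu (\sigma \theta_n + \theta_N + \theta_{N'})} = 1, \qquad C^{\sigma + +}_{n N N'} (E) \neq 0 .
\end{equation}
\end{proposition}

\begin{proof}
We use $\tau$ as the coordinate on $\bD$. By (\ref{eq:asy}),
\[ \Theta := \sigma \theta_n + \theta_N + \theta_{N'} + (\nu - 1) \pi = (|N| + |N'|) \, \tau + O(1) \]
uniformly in $\tau$ and $L$. Let $j$ be an integer such that $\tau_j = 2 \pi j / (|N| + |N'|)$ satisfies $|\tau_j - \tau_0| < r/4$. As $\tau_0$ is real, there are at least $c_0 L$ such integers. For large $L$, Rouch\'e's theorem on the circle $|\tau - \tau_j| = r/4$ gives a point inside it at which $\Theta = 2 \pi j$. Different $j$ give different points, and the first condition in (\ref{eq:res}) holds at each of them.

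At such a point, the meromorphic function $W = \ph \, y^\sigma_n y^+_N y^+_{N'}$ has period $\tau$, and so $C^{\sigma++}_{nNN'} = \nu \int_0^\tau W$. Complete $\tau$ to a basis $\tau, \widetilde\tau$ of $\cL$. By Proposition \ref{prop:floquet}, $W(t + \widetilde\tau) = \chi W(t)$ for a constant $\chi$. There is no pole on the line $\bR \tau$. On the cylinder $\bC / \bZ \tau$, exactly one pole $t_0$ lies between this line and its translate by $\widetilde\tau$. The residue theorem gives
\[ (1 - \chi) \int_0^\tau \rd t \, W = \pm 2 \pi i \, \operatorname{Res}_{t_0} W . \]
It is therefore enough to show that the residue is not zero. By Lemma \ref{lm:residue}, it is a non-zero multiple of
\[ R = 3 \big( |n|^2 + |N|^2 + |N'|^2 - 2\mu \big) \big( |n|^2 |N|^2 - (n \cdot N)^2 \big) - 4 |n|^2 |N|^2 |N'|^2 . \]
This number does not depend on $E$. Inserting (\ref{eq:NN}), we find
\[ R = 2 L^4 |b|^2 \big( |n|^2 |b|^2 - 3 (n \cdot b)^2 \big) + O(L^3), \]
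which is non-zero for large $L$ by (\ref{eq:adm}).
\end{proof}

\section{Uniqueness of the Leading Term of the Hierarchy}\label{sec:unique}

\begin{theorem}\label{thm:unique}
Let $G$ be a holomorphic first integral with $G_j = 0$ for all $j < k$. If $k$ is odd, then $G_k = 0$. If $k$ is even, then
\[ G_k (q,p;\zeta) = g \big( h(q,p), P(\zeta) \big) \qquad \text{for } (q,p) \in \cA, \]
where $g(E, \cdot)$ is a homogeneous polynomial of degree $k/2$ with coefficients holomorphic in $\bD$.
\end{theorem}

\subsection{The first two equations in Floquet coordinates}

For $E \in \bD$, $t \in \Sigma$, and a finitely supported family $c = (c^\sigma_n)_{n \in \cZ, \, \sigma = \pm}$, we define $\zeta(E,t,c)$ by
\[ w_n = c^+_n y^+_n(t) + c^-_n y^-_n(t), \qquad \pi_n = \partial_t w_n . \]
The Wronskian of $y^+_n$ and $y^-_n$ is $-2i\Omega_n \neq 0$. This is therefore a change of coordinates in each mode, and
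\begin{equation}\label{eq:dpi}
\partial_{\pi_n} = \sum_{\sigma = \pm} \frac{\sigma \, y_n^{-\sigma}(t)}{2 i \Omega_n} \, \frac{\partial}{\partial c^\sigma_n} .
\end{equation}
In the variables $(E,t,c)$ the operator $\cD_0$ is $\partial_t$. The triple $(E,T,c)$ describes the same point of phase space as $(E,0,\rho c)$, where
\[ (\rho c)^\sigma_n = e^{i \sigma \nu \theta_n} c^\sigma_n . \]
Let $f(E,c)$ and $\widetilde f(E,c)$ be the values of $G_k$ and $G_{k+1}$ at the point $(E,0,c)$. On any finite set of modes they are polynomials in $c$, with coefficients holomorphic in $\bD$.

The \emph{weight} of a monomial in $c$ is the family $(m_\kappa)_{\kappa \in \cK}$, where $m_\kappa$ is the sum of the signs $\sigma$ of its factors $c^\sigma_n$ with $|n|^2 = \kappa$. The substitution $c \mapsto \rho c$ multiplies the monomial by $\exp ( i \nu \sum m_\kappa \theta_\kappa )$.

\medskip

The equation of order $k$ in (\ref{eq:hier}) reads $\cD_0 G_k = 0$. It says that $G_k = f(E,c)$ at $(E,t,c)$ for every $t$. Taking $t = T$ gives $f(E, \rho c) = f(E,c)$. By Proposition \ref{prop:indep} and the identity theorem,
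\begin{equation}\label{eq:weight0}
\text{$f$ contains only monomials of weight zero.}
\end{equation}
This holds for all $E \in \bD$, including the resonant energies.

To write the next equation, we introduce
\begin{equation}\label{eq:X}
X^\sigma_n = - \frac{\sigma}{2 i \Omega_n} \, \frac{\partial f}{\partial c^{-\sigma}_{-n}}, \qquad \alpha_n = \frac{\partial X^+_n}{\partial c^+_n} .
\end{equation}
By (\ref{eq:weight0}), every monomial of $X^\sigma_n$ has the same weight as $c^\sigma_n$. We integrate the equation $\cD_0 G_{k+1} = - \cD_1 G_k$ from $t=0$ to $t=T$. Using (\ref{eq:dpi}) and (\ref{eq:coupling}), we obtain
\begin{equation}\label{eq:homol}
\widetilde f (E, \rho c) - \widetilde f(E,c) = 3 \lambda \sum_{\substack{n_1, n_2, n_3 \in \cZ \\ n_1 + n_2 + n_3 = 0}} \; \sum_{\sigma_1, \sigma_2, \sigma_3} C^{\sigma_1 \sigma_2 \sigma_3}_{n_1 n_2 n_3} \; c^{\sigma_1}_{n_1} c^{\sigma_2}_{n_2} X^{\sigma_3}_{n_3} .
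\end{equation}

\subsection{The high frequency limit}

\begin{proposition}\label{prop:limit}
Let $n, \sigma, m, b$ be as in Proposition \ref{prop:count}. For every $E \in \bD$ and every finitely supported $c$,
\begin{equation}\label{eq:limit}
X^\sigma_n (E,c) = - \lim_{L \to \infty} \big( \alpha_{Lb+m} (E,c) + \alpha_{-Lb-m-n} (E,c) \big) \, c^\sigma_n .
\end{equation}
\end{proposition}

\begin{proof}
Let $N, N'$ be given by (\ref{eq:NN}), and consider the holomorphic function
\[ Z_L (E) = X^\sigma_n (E,c) + \big( \alpha_N (E,c) + \alpha_{N'} (E,c) \big) \, c^\sigma_n . \]
We take $L$ so large that $|N|$ and $|N'|$ exceed $|n|$ and the length of every vector in the support of $c$. Since $b \cdot n \neq 0$, we may also assume that $|N| \neq |N'|$.

We first show that $Z_L$ vanishes at every energy satisfying (\ref{eq:res}). Regard (\ref{eq:homol}) as a polynomial identity, and extract the monomials which have the same weight as $c^\sigma_n c^+_N c^+_{N'}$. On the left they cancel, by the first condition in (\ref{eq:res}). On the right, because $|n|$, $|N|$, $|N'|$ are distinct, they come from the terms in which the pairs $(|n_j|, \sigma_j)$ are a permutation of $(|n|,\sigma)$, $(|N|,+)$, $(|N'|,+)$. The coupling is symmetric in these three pairs and depends on the modes only through them. All these terms thus carry the same non-zero factor $C^{\sigma++}_{nNN'}$, and we conclude that
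\begin{equation}\label{eq:triple}
\sum \Big( X^\sigma_{n_1} c^+_{n_2} c^+_{n_3} + c^\sigma_{n_1} X^+_{n_2} c^+_{n_3} + c^\sigma_{n_1} c^+_{n_2} X^+_{n_3} \Big) = 0
\end{equation}
identically in the Floquet coordinates. The sum runs over all $n_1 + n_2 + n_3 = 0$ with $|n_1| = |n|$, $|n_2| = |N|$ and $|n_3| = |N'|$.

We apply $\partial^2 / \partial c^+_N \partial c^+_{N'}$ to (\ref{eq:triple}) and evaluate at the given $c$. Any explicit factor $c^+_{n_2}$ or $c^+_{n_3}$ which is not differentiated vanishes there. The first term therefore contributes $X^\sigma_n$. In the second term we must have $n_3 = N'$, and hence $n_2 = N + n - n_1$. The condition $|n_2| = |N|$ becomes
\[ (n - n_1) \cdot (2N + n - n_1) = 0 . \]
For large $L$ this forces $n_1 = n$, by (\ref{eq:adm}). The second term thus contributes $\alpha_N c^\sigma_n$. Exchanging $N$ and $N'$, we see that the third contributes $\alpha_{N'} c^\sigma_n$. Hence $Z_L(E) = 0$.

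Next we bound $Z_L$. At $t=0$, the derivative of $\zeta(E,0,c)$ with respect to $c^\pm_N$ is the pair of functions $(1, \pm i \Omega_N) e^{i N \cdot x}$. By (\ref{eq:asy}), its norm in $X^s$ is $O(|N|^s)$. Since $G$ is holomorphic, $G_k(q,p;\cdot)$ is a continuous polynomial on the complexified Sobolev space, with norm locally bounded in $(q,p) \in \cA$. By (\ref{eq:X}), $\alpha_N$ is a second derivative of this polynomial in two such directions, divided by $-2i\Omega_N$. Consequently
\[ |Z_L| \leq C L^{2s} \]
on every compact subset of $\bD$, with $C$ independent of $L$. On the other hand, by Proposition \ref{prop:count}, $Z_L$ has at least $c_0 L$ zeros in $\{ |\tau - \tau_0| < r/2 \}$. Lemma \ref{lm:zeros}, applied on the discs $\{ |\tau - \tau_0| < r' \}$ with $r/2 < r' < r$, shows that $Z_L (E) \to 0$ for every $E \in \bD$.
\end{proof}

\subsection{Identification with a polynomial in the momentum}

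\begin{proof}[Proof of Theorem \ref{thm:unique}]
Fix $E \in \bD$ and a non-empty set $S$ of the form $\{ n \in \cZ : |n| \leq R_0 \}$. Let $c$ be supported in $S$, with $c^\sigma_n \neq 0$ for all $n \in S$ and both signs. We choose $b$ admissible for all $n \in S$. By Proposition \ref{prop:limit},
\begin{equation}\label{eq:ell}
X^\sigma_n = \ell_n c^\sigma_n, \qquad \ell_n = - \lim_{L \to \infty} \big( \alpha_{Lb+m} + \alpha_{-Lb-m-n} \big) \qquad \text{for } n \in S .
\end{equation}
The second formula shows that $\ell_n$ is independent of $\sigma$, and the first that it is independent of $m$.

Suppose that $n_1 + n_2 = n_3 + n_4$, with all four vectors in $S$. We use (\ref{eq:ell}) with $m = 0$ for $n_1$ and $n_3$, and with $m = n_3 - n_2 = n_1 - n_4$ for $n_2$ and $n_4$. Then both $\ell_{n_1} + \ell_{n_2}$ and $\ell_{n_3} + \ell_{n_4}$ are equal to
\[ - \lim_{L \to \infty} \big( \alpha_{Lb} + \alpha_{Lb + n_3 - n_2} + \alpha_{-Lb - n_1} + \alpha_{-Lb - n_3} \big) . \]
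Thus
\begin{equation}\label{eq:four}
\ell_{n_1} + \ell_{n_2} = \ell_{n_3} + \ell_{n_4} .
\end{equation}
In particular, $\ell_n + \ell_{-n}$ has a value $\ell$ which is the same for all $n \in S$. From (\ref{eq:X}) and (\ref{eq:ell}) we get
\begin{equation}\label{eq:grad}
c^+_n \frac{\partial f}{\partial c^+_n} = i \ell_{-n} I_n, \qquad c^-_{-n} \frac{\partial f}{\partial c^-_{-n}} = - i \ell_n I_n, \qquad \text{where } I_n = 2 \Omega_n c^+_n c^-_{-n} .
\end{equation}
By (\ref{eq:weight0}), each monomial of $f$ has as many factors with sign $+$ as with sign $-$. Therefore
\[ 0 = \sum_{n \in S} \Big( c^+_n \frac{\partial f}{\partial c^+_n} - c^-_{-n} \frac{\partial f}{\partial c^-_{-n}} \Big) = i \ell \sum_{n \in S} I_n . \]
For $c$ in a dense open set it follows that $\ell = 0$, that is, $\ell_{-n} = -\ell_n$. The two derivatives in (\ref{eq:grad}) are then equal, and by continuity they are equal as polynomials. Each monomial of $f$ thus contains $c^+_n$ and $c^-_{-n}$ to the same power. As $S$ is arbitrary, $f$ is a homogeneous polynomial of degree $k/2$ in the variables $I_n$ on every finite set of modes, and $f=0$ if $k$ is odd.

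Let $\delta(n) = \partial f / \partial I_n$. By (\ref{eq:grad}), $\delta(n) = - i \ell_n$ at the points just considered. Hence
\begin{equation}\label{eq:delta}
\delta(-n) = -\delta(n), \qquad \delta(n_1) + \delta(n_2) = \delta(n_3) + \delta(n_4) \quad \text{if } n_1 + n_2 = n_3 + n_4 .
\end{equation}
These are polynomial identities, so they hold for all vectors in $\cZ$ and all finitely supported $I$. The relations $n + n = 3n + (-n)$ and $2n + 2n = 3n + n$ give $\delta(3n) = 3\delta(n)$ and $\delta(2n) = 2\delta(n)$. The relation $(n + n') + (-n') = 2n + (-n)$ then gives
\[ \delta(n + n') = \delta(n) + \delta(n') \]
whenever $n, n', n+n' \in \cZ$. With $\delta(0) = 0$, the map $\delta$ is thus additive on $\Gamma^*$.

Choose a basis $e_1, \dots, e_d$ of $\Gamma^*$ and write $n = \sum_j n^j e_j$. We have shown that
\[ \frac{\partial f}{\partial I_n} = \sum_{j=1}^d n^j \frac{\partial f}{\partial I_{e_j}} . \]
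So $f$ is unchanged if we replace each $I_{e_j}$ by $\sum_n n^j I_n$ and set all other variables to zero. This means that
\[ f(E,c) = g \Big( E, \sum_{n \in \cZ} n I_n \Big) \]
for a homogeneous polynomial $g(E,\cdot)$ of degree $k/2$, whose coefficients are holomorphic in $\bD$. Finally, the value of the Wronskian gives, at every $t$,
\[ P = \frac{i}{2} \sum_{n \in \cZ} n \, ( w_n \pi_{-n} - \pi_n w_{-n} ) = \sum_{n \in \cZ} n I_n . \]
Thus $G_k = g(h,P)$ for $(q,p) \in \cA$ and finitely supported $\zeta$. By continuity, the same holds for all $\zeta$.
\end{proof}

\appendix

\section{A Residue and a Bound for Functions with Many Zeros}

The first lemma is the point at which the $\phi^4$ equation differs from an integrable one.

\begin{lemma}\label{lm:residue}
Let $E \in \bD$, let $n_1 + n_2 + n_3 = 0$ with $n_j \in \cZ$, and put $\kappa_j = |n_j|^2$. For all signs $\sigma_j$, the residue of $\ph \, y^{\sigma_1}_{n_1} y^{\sigma_2}_{n_2} y^{\sigma_3}_{n_3}$ at a pole of $\ph$ is a non-zero multiple of
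\[ R = 3 (\kappa_1 + \kappa_2 + \kappa_3 - 2\mu) \big( \kappa_1 \kappa_2 - (n_1 \cdot n_2)^2 \big) - 4 \kappa_1 \kappa_2 \kappa_3 . \]
\end{lemma}

\begin{proof}
We move the pole to $t=0$. Since $\ph^2$ is even, $\ph = A t^{-1} \psi$ with
\[ \psi = 1 + a_1 t^2 + a_2 t^4 + a_3 t^6 + O(t^8) . \]
Equation (\ref{eq:osc}) gives
\begin{equation}\label{eq:a}
\lambda A^2 = -2, \qquad a_1 = \mu/6, \qquad 7 a_3 = 3 a_1 a_2 + a_1^3 .
\end{equation}
With $\xi = \kappa/6$, the coefficient in (\ref{eq:hill}) is
\[ -6 t^{-2} + 6 (\xi - a_1) - 6 (2 a_2 + a_1^2) t^2 - 12 (a_3 + a_1 a_2) t^4 + O(t^6) . \]
The even solution is $t^{-2} Y$, where $Y = 1 + b_1 t^2 + b_2 t^4 + b_3 t^6 + O(t^8)$ and
\[ b_1 = \xi - a_1, \qquad b_2 = \frac32 (b_1^2 - 2 a_2 - a_1^2), \qquad b_3 = b_1 (2 a_2 + a_1^2 - b_2) + 2 (a_3 + a_1 a_2) . \]
Ordering by powers of $\xi$, we have $Y = Y_0 + \xi Y_1 + \xi^2 Y_2 + \xi^3 Y_3 + O(t^8)$, with
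\begin{align*}
Y_0 &= 1 - a_1 t^2 - 3 a_2 t^4 - 5 a_3 t^6, & Y_1 &= t^2 - 3 a_1 t^4 + (5 a_2 - 2 a_1^2) t^6, \\
Y_2 &= \frac32 t^4 + \frac92 a_1 t^6, & Y_3 &= - \frac32 t^6 .
\end{align*}

Each Floquet solution has a double pole. It is therefore a non-zero multiple of $t^{-2} Y$ plus a multiple of the odd solution, which is $O(t^3)$. In the product with $\ph$, a term containing exactly one odd solution is an even function, and a term containing two or three is regular. Neither has a residue. So the residue we want is a non-zero multiple of
\[ \big[ \psi \, Y(\xi_1) Y(\xi_2) Y(\xi_3) \big], \qquad \xi_j = \kappa_j/6, \]
where the brackets denote the coefficient of $t^6$.

By (\ref{eq:a}),
\[ [\psi Y_0^3] = -14 a_3 + 6 a_1 a_2 + 2 a_1^3 = 0 . \]
From $\psi Y_0 = 1 + O(t^4)$ and $\psi Y_0^2 = 1 - a_1 t^2 - (a_1^2 + 5 a_2) t^4 + O(t^6)$ we find
\begin{align*}
[\psi Y_0^2 Y_1] &= 0, & [\psi Y_0^2 Y_2] &= 3 a_1, & [\psi Y_0 Y_1^2] &= -6 a_1, \\
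[\psi Y_0^2 Y_3] &= -\frac32, & [\psi Y_0 Y_1 Y_2] &= \frac32, & [\psi Y_1^3] &= 1 .
\end{align*}
All other products are $O(t^8)$. Adding the contributions, and setting $D = \sum_j \xi_j^2 - 2 \sum_{i<j} \xi_i \xi_j$, we obtain
\begin{align*}
\big[ \psi \, Y(\xi_1) Y(\xi_2) Y(\xi_3) \big] &= 3 a_1 D - \frac32 \sum_j \xi_j^3 + \frac32 \sum_{i \neq j} \xi_i^2 \xi_j + \xi_1 \xi_2 \xi_3 \\
&= \Big( 3 a_1 - \frac32 \sum_j \xi_j \Big) D - 8 \, \xi_1 \xi_2 \xi_3 .
\end{align*}
Since $\kappa_3 = \kappa_1 + \kappa_2 + 2 n_1 \cdot n_2$, we have
\[ D = (\xi_3 - \xi_1 - \xi_2)^2 - 4 \xi_1 \xi_2 = - \frac19 \big( \kappa_1 \kappa_2 - (n_1 \cdot n_2)^2 \big) . \]
The coefficient is therefore $R/108$.
\end{proof}

The second lemma is a standard consequence of the maximum principle.

\begin{lemma}\label{lm:zeros}
Let $Z$ be holomorphic and bounded on the unit disc, with at least $K$ distinct zeros in $\{ |\eta| \leq a \}$, where $a<1$. Then
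\[ |Z(\eta)| \leq \Big( \frac{|\eta| + a}{1 + a |\eta|} \Big)^K \sup |Z| \qquad \text{for } |\eta| < 1, \]
and the number in parentheses is smaller than one.
\end{lemma}

\begin{proof}
Let $\eta_1, \dots, \eta_K$ be such zeros, and put $B(\eta) = \prod_j (\eta - \eta_j)/(1 - \overline{\eta}_j \eta)$. The quotient $Z/B$ is holomorphic, and $|B| \to 1$ at the unit circle. Hence $|Z| \leq |B| \sup |Z|$. Each factor of $B$ has modulus at most $(|\eta| + a)/(1 + a|\eta|)$, which is less than one because $(1-a)(1-|\eta|) > 0$.
\end{proof}

\end{document}
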